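\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[Identities of the Lie algebras $U_1$ and $W_1$]{Ordinary and graded identities of the Lie algebras $U_1$ and $W_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field of characteristic zero, and consider the Lie algebras $U_1=\mathrm{Der}\,K[t,t^{-1}]$ and $W_1=\mathrm{Der}\,K[t]$. We prove that all their polynomial identities follow from the standard Lie identity of degree five. This settles a conjecture from the 1980s. Fidelis and Koshlukov found a basis of the graded identities of $U_1$ for its natural $\mathbb{Z}$-grading. We extend their description to every grading of $U_1$ by an abelian group, the trivial one included. If the support generates the group, then a finite basis exists exactly when the group is finite.
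\end{abstract}

\maketitle

\section{Introduction}

Lie algebras of vector fields are the basic examples of infinite-dimensional simple Lie algebras with a polynomial identity. The smallest of them are the algebras $W_1$ and $U_1$ of polynomial and of Laurent polynomial vector fields in one variable. Both have a natural $\mathbb{Z}$-grading with components of dimension at most one, and the corresponding graded identities are well understood. Freitas, Koshlukov and Krasilnikov \cite{FKK} described those of $W_1$ in characteristic zero. Fidelis and Koshlukov \cite{FK} gave a basis for $U_1$ over infinite fields of characteristic different from two, and proved that no finite basis exists. They treated characteristic two in \cite{FK2}. The Virasoro algebra was studied in \cite{FDK,FR}.

The ordinary identities, that is, those of the trivial grading, have proved much harder. In characteristic zero they are the same for $U_1$ and $W_1$. Bergman, Razmyslov and Sumenkov found independently in the 1970s that they include the standard Lie identity of degree five. It was conjectured in the 1980s that this identity implies all the others; see \cite{Raz}, \cite[Section 14.3.2]{Bah}, and the historical account in \cite{DMS}. Razmyslov \cite{Raz} described the simple Lie algebras satisfying the standard identity. Pogudin and Razmyslov \cite{PR} proved that a semiprime Lie algebra satisfying it satisfies all identities of $W_1$. Molev \cite{Mol} computed the cocharacter of $W_1$, following work of Kirillov and Kontsevich \cite{KK}. Recently Dotsenko, Mashurov and Sartayev \cite{DMS} (see also \cite{MS}) proved that every invariant multilinear operation on $W_1$ is a Lie polynomial. Their paper records the conjecture as open. Finding a basis of the ordinary identities is also the problem that motivated \cite{FKK} and \cite{FK}.

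In this paper we prove the conjecture. We then obtain a basis of the graded identities of $U_1$ for every grading by an abelian group. The natural grading turns out to be the only one with infinite support, and for it we quote \cite{FK}. For all other gradings the basis consists of graded copies of the standard identity. We also show that the standard identity is not a basis over an infinite field of positive characteristic.

The proof has two parts. First we bound the identities of degree $n$ which do not follow from those of lower degree by the homology of an explicit complex. This complex consists of the sections of a complex of vector bundles on a projective space, and the latter has only one nonzero homology sheaf. Bott's theorem then shows that a new identity must correspond to one of the partitions
\[
(1^n),\qquad (2,1^{n-2}),\qquad (n-4,2,1,1).
\]
The first two give only standard identities. The third is excluded by a short computation, in which we use the graded identity of degree three from \cite{FKK,FK}.

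Several of our tools are well known. The use of the cohomology of vector fields to study invariant operators goes back to Feigin and Fuchs \cite{FF}, and the homology of $W_1$-valued currents was considered by Dotsenko \cite{Dot}. Our complex is a variant of the complexes that compute representation homology \cite{BFPRW}. The way we apply Bott's theorem follows the geometric method for syzygies \cite{Wey} and the treatment of equivariant modules over symmetric algebras in \cite{SS}. Symbols of Lie polynomials appear in \cite{KK,Mol}.

\section{Definitions and preliminary results}\label{prelim}

Except in Remark \ref{charp}, the field $K$ has characteristic zero. The algebra $U_1$ has the basis $e_i=t^{i+1}d/dt$, $i\in\mathbb{Z}$, with
\[
[e_i,e_j]=(j-i)e_{i+j},
\]
and $W_1$ is spanned by the $e_i$ with $i\geq -1$. The natural grading assigns the degree $i$ to $e_i$.

Commutators are left normed, and $(\ad x)y=[x,y]$. We write $T(L)$ for the T-ideal of identities of a Lie algebra $L$, and $P_n$ for the space of multilinear Lie polynomials in $x_1,\ldots,x_n$. Every T-ideal is generated by its multilinear elements. The commutators $[x_n,x_{\sigma(1)},\ldots,x_{\sigma(n-1)}]$, $\sigma\in S_{n-1}$, form a basis of $P_n$. The standard Lie polynomial of degree $n$ is
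\[
\St_n=\sum_{\sigma\in S_{n-1}}\sgn(\sigma)[x_n,x_{\sigma(1)},\ldots,x_{\sigma(n-1)}].
\]

A commutative algebra with a derivation $u\mapsto u'$ is a Lie algebra under the \emph{Wronskian bracket} $[u,v]=uv'-u'v$. For $f\in P_n$ there is a universal formula
\[
f(u_1,\ldots,u_n)=\sum_{j_1+\cdots+j_n=n-1}c_{j_1\ldots j_n}u_1^{(j_1)}\cdots u_n^{(j_n)}.
\]
The \emph{symbol} of $f$ is the polynomial $\varphi(f)=\sum c_{j_1\ldots j_n}a_1^{j_1}\cdots a_n^{j_n}$.

\begin{lemma}\label{symbol}
The algebras $U_1$, $W_1$ and $K[[t]]\,d/dt$ have the same identities, and $T(U_1)\cap P_n=\ker\varphi$. For $f\in P_n$ and integers $a_1,\ldots,a_n$ we have
\begin{equation}\label{eval}
f(e_{a_1},\ldots,e_{a_n})=\varphi(f)(a_1,\ldots,a_n)\,e_{a_1+\cdots+a_n}.
\end{equation}
\end{lemma}
\begin{proof}
In all three algebras the product is the Wronskian bracket for $d/dt$. All three contain the polynomials, whose derivatives at $0$ can be prescribed arbitrarily up to any given order. This proves the first statement. For \eqref{eval}, identify $e_a$ with $t^a$ and use the Wronskian bracket for the derivation $t\,d/dt$.
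\end{proof}

\begin{lemma}\label{standard}
The polynomial $\St_5$ is an identity of $U_1$. For $n\geq5$, every $f\in P_n$ which is alternating in $x_1,\ldots,x_{n-1}$ is a consequence of $\St_5$.
\end{lemma}
\begin{proof}
The symbol of $\St_5$ has degree $4$ and is divisible by a Vandermonde determinant of degree $6$, so it is zero. The above basis of $P_n$ shows that $f$ is a multiple of $\St_n$. Grouping the terms of $\St_n$ by their last entry, we see that $\St_n$ follows from $\St_{n-1}$.
\end{proof}

Let $G$ be an abelian group and let $L=\bigoplus_{g\in G}L_g$ be a graded Lie algebra. A Lie polynomial in variables $x_i^g$, $g\in G$, is a graded identity of $L$ if it vanishes whenever each $x_i^g$ is replaced by an element of $L_g$. A \emph{basis} of the graded identities is a set which generates them as an ideal closed under graded endomorphisms. We always assume that the support $\{g\mid L_g\neq0\}$ generates $G$. Passing to a larger group only adds the identities $x^g\equiv0$ for the new degrees.

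\begin{theorem}[\cite{FK}, Theorem 2.3 and Section 5]\label{FKthm}
For the natural grading of $U_1$, the polynomials $[x_1^a,x_2^a]$ and
\begin{equation}\label{cubic}
\alpha[x_1^a,x_2^b,x_3^c]-\beta[x_1^a,x_3^c,x_2^b],
\end{equation}
where $a,b,c\in\mathbb{Z}$, $\alpha=(c-a)(b-c-a)$ and $\beta=(b-a)(c-b-a)$, form a basis of the graded identities. There is no finite basis.
\end{theorem}

We can now state our results.

\begin{theorem}\label{main}
Over a field of characteristic zero, the standard polynomial $\St_5$ is a basis of the polynomial identities of $U_1$ and of $W_1$.
\end{theorem}

\begin{theorem}\label{graded}
Let $K$ be a field of characteristic zero, and let $U_1$ be graded by an abelian group $G$ which is generated by the support.
\begin{enumerate}
\item[(i)] If $G$ is finite, then the polynomials $\St_5(x_1^{g_1},\ldots,x_5^{g_5})$, $g_1,\ldots,g_5\in G$, form a basis of the graded identities.
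\item[(ii)] If $G$ is infinite, then an isomorphism $G\cong\mathbb{Z}$ turns the grading into the natural one, so that Theorem \ref{FKthm} gives a basis.
\end{enumerate}
In particular, the graded identities have a finite basis if and only if $G$ is finite.
\end{theorem}

All the spaces of multilinear polynomials involved here are compatible with extension of scalars. In the proofs we therefore assume that $K$ is algebraically closed.

\section{Identities that are linear in four variables}\label{four}

In this section the elements of $P_k$ are written in the variables $y_1,\ldots,y_k$, and $x$ is one more variable. Put $E_k=K[a_1,\ldots,a_k]\otimes P_k$. We extend $\varphi$ to a homomorphism of $K[a_1,\ldots,a_k]$-modules $E_k\to K[a_1,\ldots,a_k]$, and define a linear map $\pi$ on $E_k$ by
\[
\pi(a_1^{m_1}\cdots a_k^{m_k}f)=f\bigl((\ad x)^{m_1}y_1,\ldots,(\ad x)^{m_k}y_k\bigr).
\]

\begin{lemma}\label{bridge}
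The image of $\pi$ consists of all Lie polynomials in $x,y_1,\ldots,y_k$ that are linear in each $y_i$. For $g\in E_k$, we have $\pi(g)\in T(U_1)$ if and only if $\varphi(g)=0$.
\end{lemma}
\begin{proof}
The first statement holds because $\ad x$ is a derivation. If $\pi(g)$ is an identity, we substitute $x=e_0$, $y_i=e_{a_i}$ and obtain $\varphi(g)=0$ from \eqref{eval}.

Conversely, let $\varphi(g)=0$. We evaluate $\pi(g)$ in $K[[t]]\,d/dt$. For $x=d/dt$ the operator $\ad x$ differentiates the coefficient of a vector field. Hence $\pi(g)$ becomes the differential expression in the $y_i$ whose symbol is $\varphi(g)$, and it vanishes. A formal change of coordinate takes any $u\,d/dt$ with $u(0)\neq0$ to $d/dt$, so $\pi(g)$ vanishes for such $x$ as well. For arbitrary $u$, the value at $x=(u+\xi)\,d/dt$ is a polynomial in $\xi\in K$ which vanishes for $\xi\neq-u(0)$. Thus it is zero.
\end{proof}

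Now let $k=4$. We use the coordinates $s=a_1+a_2+a_3+a_4$ and
\[
b_1=a_1+a_2-a_3-a_4,\quad b_2=a_1-a_2+a_3-a_4,\quad b_3=a_1-a_2-a_3+a_4,
\]
with the index of $b_i$ taken modulo $3$. Let $\gamma$ be the cycle $2\to3\to4\to2$, acting on the indices of both the $y_i$ and the $a_i$. It commutes with $\varphi$, fixes $s$, and takes $b_i$ to $b_{i+1}$. Put
\[
Z=[y_1,y_2,y_3,y_4]+[y_1,y_2,y_4,y_3],\qquad Z^*=[y_3,y_4,y_1,y_2]+[y_3,y_4,y_2,y_1],
\]
and define $A_i$, $B_i\in P_4$, with $i$ modulo $3$, by
\[
A_1=-4[[y_1,y_2],[y_3,y_4]],\quad B_2=-4(Z+Z^*),\quad A_{i+1}=\gamma A_i,\quad B_{i+1}=\gamma B_i.
\]

\begin{lemma}\label{basis4}
The elements $A_i$, $B_i$ form a basis of $P_4$, and
\begin{align*}
\varphi(A_i)&=w_i,\quad\text{where } w_i=b_i(b_{i+1}^2-b_{i+2}^2),\\
\varphi(B_i)&=b_i(s^2+3b_{i+2}^2-b_i^2+b_{i+1}^2)+4sb_{i+1}b_{i+2}.
\end{align*}
The algebra $U_1$ has no nonzero identities of degree at most $4$.
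\end{lemma}
\begin{proof}
We have $2(a_1-a_2)=b_2+b_3$, $2(a_3-a_4)=b_2-b_3$ and $2(a_1+a_2)=s+b_1$. By \eqref{eval},
\begin{align*}
\varphi(A_1)&=-4(a_2-a_1)(a_4-a_3)(a_3+a_4-a_1-a_2)=w_1,\\
-8\varphi(Z)&=(b_2+b_3)\bigl((s+b_1)(s+3b_1)-(b_2-b_3)^2\bigr),\\
-8\varphi(Z^*)&=(b_2-b_3)\bigl((s-b_1)(s-3b_1)-(b_2+b_3)^2\bigr).
\end{align*}
Adding the last two lines gives $\varphi(B_2)$, and applying $\gamma$ gives the remaining formulas. The six symbols are linearly independent, as one sees by looking first at the coefficient of $s^2$. Since $\dim P_4=6$, we have a basis, and $\varphi$ is injective on $P_4$. A nonzero multilinear identity of lower degree would give one of degree $4$ after commuting with new variables.
\end{proof}

\begin{proposition}\label{fourprop}
Every identity $f(x,y_1,y_2,y_3,y_4)$ of $U_1$ which is linear in each $y_i$ is a consequence of the identities of $U_1$ of degree $5$.
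\end{proposition}
\begin{proof}
Let $\mathcal{N}$ be the set of those $g\in E_4$ for which $\pi(g)$ follows from the identities of degree $5$. Multiplication by $a_i$ corresponds to the substitution $y_i\mapsto[x,y_i]$. Hence $\mathcal{N}$ is a $\gamma$-stable submodule of $\ker\varphi$. By Lemma \ref{bridge} we must prove that $\mathcal{N}=\ker\varphi$. Let $E'$ be the submodule of $E_4$ generated by $A_1$, $A_2$, $A_3$.

\emph{Step 1.} Consider the elements $\ell_0=b_1A_1+b_2A_2+b_3A_3$ and
\[
\ell_i=b_{i+1}B_{i+2}-b_{i+2}B_{i+1}-4sA_i+2b_{i+2}A_{i+1}+4b_{i+1}A_{i+2},\qquad i=1,2,3.
\]
Clearly $\varphi(\ell_0)=0$. Moreover
\[
b_2\varphi(B_3)-b_3\varphi(B_2)=4sw_1+b_2b_3(4b_2^2-2b_3^2-2b_1^2)=4sw_1-2b_3w_2-4b_2w_3,
\]
so $\varphi(\ell_1)=0$, and by symmetry $\varphi(\ell_2)=\varphi(\ell_3)=0$. The polynomials $\pi(\ell_i)$ have degree $5$. Therefore $\ell_0,\ldots,\ell_3\in\mathcal{N}$.

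\emph{Step 2.} We claim that $E'\cap\ker\varphi\subseteq\mathcal{N}$. Besides $\ell_0$, the module $\mathcal{N}$ contains
\[
b_1\ell_1+b_2\ell_2+b_3\ell_3+4s\ell_0=6(b_2b_3A_1+b_3b_1A_2+b_1b_2A_3).
\]
The cross product of $\mathbf{b}=(b_1,b_2,b_3)$ and $\mathbf{b}^*=(b_2b_3,b_3b_1,b_1b_2)$ is $\mathbf{w}=(w_1,w_2,w_3)$. If $\mathbf{r}$ is a triple of polynomials with $\mathbf{r}\cdot\mathbf{w}=0$, then $\mathbf{r}=\xi\mathbf{b}+\eta\mathbf{b}^*$ with rational functions $\xi$, $\eta$. We have $\xi\mathbf{w}=\mathbf{r}\times\mathbf{b}^*$ and $\eta\mathbf{w}=\mathbf{b}\times\mathbf{r}$, and the $w_i$ have no common factor. Hence $\xi$ and $\eta$ are polynomials, and the claim follows.

\emph{Step 3.} Regard $\alpha$ and $\beta$ from \eqref{cubic} as polynomials in $(a,b,c)=(a_1,a_2,a_3)$. They are the symbols of $[y_1,y_3,y_2]$ and $[y_1,y_2,y_3]$, respectively. By Lemma \ref{bridge},
\[
\pi\bigl(\alpha[y_1,y_2,y_3]-\beta[y_1,y_3,y_2]\bigr)
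\]
is an identity of degree $5$. Substituting $[y_1,y_2]$, $y_3$, $y_4$ for $y_1$, $y_2$, $y_3$ we obtain
\[
h_1=32\bigl(\alpha[y_1,y_2,y_3,y_4]-\beta[y_1,y_2,y_4,y_3]\bigr)\in\mathcal{N},
\]
where now $(a,b,c)=(a_1+a_2,a_3,a_4)$. Modulo $E'$ both commutators are congruent to $Z/2$. Comparing the coefficients of $s^2$ in the symbols shows that $Z\equiv-(B_2+B_3)/8$. Since $\alpha-\beta=(b-c)(b+c-a)=-b_1(b_2-b_3)/2$, we get
\[
h_1\equiv b_1(b_2-b_3)(B_2+B_3)\pmod{E'}.
\]
Put $h_2=\gamma h_1$ and $h_3=\gamma h_2$. Modulo $E'$, each $h_i$ is a combination of $B_1$, $B_2$, $B_3$ with coefficients in $R=K[b_1,b_2,b_3]$. The substitution $B_j\mapsto b_j$ takes this combination to $w_i$.

\emph{Step 4.} Let $g\in\ker\varphi$, and write
\[
g\equiv\sum_{k=0}^{r}s^k\sum_{i=1}^3q_{ik}B_i\pmod{E'},\qquad q_{ik}\in R.
\]
The $w_i$ do not involve $s$. Hence the coefficient of $s^{r+2}$ in the equality $\varphi(g)=0$ gives $\sum q_{ir}b_i=\sum p_iw_i$ for some $p_i\in R$. By Step 3,
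\[
\sum q_{ir}B_i-\sum p_ih_i\equiv\sum q_iB_i\pmod{E'},\qquad q_i\in R,\quad \sum q_ib_i=0.
\]
The relations between $b_1$, $b_2$, $b_3$ are generated by the Koszul relations. So $\sum q_iB_i$ is congruent to an $R$-linear combination of $\ell_1$, $\ell_2$, $\ell_3$. Thus we can remove the terms with $k=r$ by subtracting from $g$ an element of $\mathcal{N}$. After finitely many such steps we reach $E'\cap\ker\varphi$, and Step 2 completes the proof.
\end{proof}

\section{A complex attached to the Wronskian bracket}\label{complex}

Fix $n\geq2$ and a vector space $V$ with basis $x_1,\ldots,x_N$, where $N\geq2n$. We write $\mathbb{S}_\mu V$ for the irreducible $GL(V)$-module of highest weight $\mu$. Complexes are graded by a homological degree, differentials lower it by one, and the Koszul sign rule is applied to it throughout.

Let $\mathcal{C}$ be the free graded commutative algebra on the generators $z_{B,j}$, where $B\subseteq\{1,\ldots,N\}$, with $j\geq0$ if $B\neq\emptyset$ and $j\geq2$ if $B=\emptyset$. We assign to $z_{B,j}$
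\[
\text{the homological degree } |B|-1,\quad\text{the \emph{degree} } |B|,\quad\text{the \emph{order} } |B|+j-1.
\]
The \emph{length} of a monomial is the number of its factors with $B\neq\emptyset$. For fixed $j$ and $r$, the group $GL(V)$ acts on the $z_{B,j}$ with $|B|=r$ as on the standard basis of $\Lambda^rV$.

Let $\theta_1,\ldots,\theta_N$ be the dual basis of $V^*$, regarded as anticommuting variables of homological degree $-1$. Let $\theta_B$ be the product of the $\theta_i$, $i\in B$, in increasing order. Put
\[
z_B=\sum_jz_{B,j}\frac{t^j}{j!},\qquad c=z_\emptyset,\qquad \mathbf{y}=\sum_{B\neq\emptyset}z_B\theta_B,\qquad \mathbf{z}=c+\mathbf{y}.
\]
The series $\mathbf{z}$ is $GL(V)$-invariant and has homological degree $-1$. A prime denotes $d/dt$. We define an odd derivation $d$ of $\mathcal{C}$ by comparing the coefficients of $t^j\theta_B$ in
\begin{equation}\label{MC}
d\mathbf{z}=-\mathbf{z}\mathbf{z}'.
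\end{equation}
This is consistent for $B=\emptyset$ because $cc'$ is divisible by $t^2$. Since $\mathbf{z}$ and $\mathbf{z}'$ are odd,
\[
d^2\mathbf{z}=\mathbf{z}\mathbf{z}'\mathbf{z}'-\mathbf{z}(\mathbf{z}'\mathbf{z}'+\mathbf{z}\mathbf{z}'')=0.
\]
The differential $d$ commutes with $GL(V)$ and preserves the degree and the order. We have $d=d_0+d_1$, where $d_0$ preserves the length and $d_1$ raises it by one. In terms of the Wronskian bracket,
\begin{equation}\label{split}
d_0c=-cc',\qquad d_0z_B=-[c,z_B]\ \ (B\neq\emptyset),\qquad d_1c=0,\qquad d_1\mathbf{y}=-\tfrac12[\mathbf{y},\mathbf{y}].
\end{equation}
We denote by $C^{(n)}$ the subcomplex of elements of degree $n$ and order $n-1$. The goal of this section is the following proposition.

\begin{proposition}\label{homology}
We have $H_h(C^{(n)})=0$ for $h<0$. If $\mathbb{S}_\mu V$ occurs in $H_0(C^{(n)})$, then $\mu=(1^n)$. If it occurs in $H_1(C^{(n)})$, then $\mu=(1^n)$, or $\mu=(2,1^{n-2})$, or else $n\geq6$ and $\mu=(n-4,2,1,1)$.
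\end{proposition}

We need two classical results. Let $\mathbb{P}=\mathrm{Proj}\,\Sym V$, with its tautological sequence
\[
0\to\mathcal{R}\to V\otimes\mathcal{O}\to\mathcal{O}(1)\to0.
\]
Let $\lambda=(\lambda_1,\ldots,\lambda_{N-1})$ be a partition, $a\in\mathbb{Z}$ and $0\leq i\leq N-1$. Put
\begin{equation}\label{bott}
\mu=(\lambda_1-1,\ldots,\lambda_i-1,\ a+i,\ \lambda_{i+1},\ldots,\lambda_{N-1}).
\end{equation}
Bott's theorem (\cite{Bott}, \cite[Corollary 4.1.9]{Wey}) says that $H^i(\mathbb{P},\mathcal{O}(a)\otimes\mathbb{S}_\lambda\mathcal{R})$ is $\mathbb{S}_\mu V$ if the sequence $\mu$ is nonincreasing, and is zero otherwise.

Littlewood's formula (\cite[Proposition 2.3.9]{Wey}) says that, for a vector space $V_0$, the module $\Lambda^m(\Lambda^2V_0)$ is the direct sum of the $\mathbb{S}_\lambda V_0$ where, in Frobenius notation,
\begin{equation}\label{littlewood}
\lambda=(p_1-1,\ldots,p_r-1\mid p_1,\ldots,p_r),\qquad p_1>\cdots>p_r\geq1,\quad \sum p_j=m.
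\end{equation}
Such a partition has $p_1+1$ rows.

From now on $V_0$ is the span of $x_2,\ldots,x_N$. Let $\mathcal{D}$ be the free graded commutative algebra on $\bigoplus_{r\geq2}\Lambda^rV_0$, where $\Lambda^rV_0$ has homological degree $r-1$. Let $D_m$ be the subspace of homological degree $n-1$ spanned by products of $m$ generators. It can be nonzero only for $1\leq m\leq n-1$. It is a polynomial $GL(V_0)$-module of degree $n-1+m$, and
\begin{equation}\label{top}
D_{n-1}=\Lambda^{n-1}(\Lambda^2V_0).
\end{equation}

\begin{lemma}\label{sheaf}
There is a $GL(V)$-equivariant vector bundle $\mathcal{H}$ on $\mathbb{P}$ such that
\[
H_h(C^{(n)})\cong H^{n-1-h}(\mathbb{P},\mathcal{H})
\]
as $GL(V)$-modules, for all $h$. It has an equivariant filtration whose factors are of the form $\mathcal{O}(1-m)\otimes\mathbb{S}_\lambda\mathcal{R}$, where $1\leq m\leq n-1$ and $\mathbb{S}_\lambda V_0$ occurs in $D_m$.
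\end{lemma}
\begin{proof}
The only generators of order zero are the $z_{\{i\},0}$, and we identify the algebra they generate with $\Sym V$. They are cycles, by \eqref{split} and because $c(0)=c'(0)=0$. Hence $d$ is linear over $\Sym V$. Every other generator has positive order, and its degree is at most twice its order. Therefore the part of $\mathcal{C}$ of order $n-1$ is a bounded complex of free graded $\Sym V$-modules
\[
\bigoplus_{e=0}^{2n-2}M_e\otimes\Sym V.
\]
Here $M_e$ is the finite-dimensional space spanned by the monomials of degree $e$ and order $n-1$ in the generators of positive order.

Passing to sheaves and twisting by $n$, we get an equivariant complex of vector bundles $\mathcal{M}=\bigoplus_eM_e\otimes\mathcal{O}(n-e)$. Its complex of global sections is $C^{(n)}$. Since $n-e>-N$, the terms of $\mathcal{M}$ have no higher cohomology. Thus the hypercohomology of $\mathcal{M}$ is the homology of $C^{(n)}$.

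The group $GL(V)$ is transitive on $\mathbb{P}$, so the differentials of $\mathcal{M}$ have constant rank. Hence the homology sheaves are homogeneous vector bundles, and their fibres are the homology of the fibres of $\mathcal{M}$. We compute the latter at the point $o$ given by $z_{\{1\},0}=1$ and $z_{\{i\},0}=0$ for $i>1$. The fibre of $\mathcal{R}$ at $o$ is $V_0$, and $GL(V_0)$ acts trivially on the fibre of $\mathcal{O}(1)$.

The fibre $\mathcal{M}(o)$ is the part of order $n-1$ of the free graded commutative algebra on the generators of positive order. At $o$ we have $\mathbf{z}=\theta_1+\tilde{\mathbf{z}}$, where $\tilde{\mathbf{z}}$ is linear in these generators, and \eqref{MC} becomes
\[
d\tilde{\mathbf{z}}=-\theta_1\tilde{\mathbf{z}}'-\tilde{\mathbf{z}}\tilde{\mathbf{z}}'.
\]
Filter $\mathcal{M}(o)$ by the number of factors of a monomial. This filtration is finite. The associated graded differential $\delta$ comes from the term $-\theta_1\tilde{\mathbf{z}}'$, so that
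\[
\delta z_{\{1\}\cup B,\,j}=\pm z_{B,\,j+1},\qquad \delta z_{B,j}=0\qquad(1\notin B).
\]
For $B=\emptyset$ the first formula pairs the $z_{\{1\},j}$, $j\geq1$, with all the generators $z_{\emptyset,j+1}$. For $B\neq\emptyset$ it pairs the $z_{\{1\}\cup B,j}$, $j\geq0$, with the $z_{B,j+1}$. The generators of positive order that remain unpaired are the $z_{B,0}$ with $1\notin B$ and $|B|\geq2$.

In characteristic zero, forming the free graded commutative algebra commutes with homology. Hence the homology of $\delta$ is the part of order $n-1$ of the algebra on the unpaired generators, which is $\mathcal{D}$. On $\mathcal{D}$ the order equals the homological degree. So the homology of $\delta$ lies in the single homological degree $n-1$, and the spectral sequence of the filtration degenerates. It follows that $\mathcal{H}=H_{n-1}(\mathcal{M})$ is the only nonzero homology sheaf, and that its fibre at $o$ is isomorphic to $\bigoplus_mD_m$ as a $GL(V_0)$-module. This proves the first statement.

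The stabilizer of $o$ is a parabolic subgroup with Levi factor $GL_1\times GL(V_0)$, and its unipotent radical acts trivially on irreducible modules. A composition series of the fibre therefore gives a filtration of $\mathcal{H}$ with factors $\mathcal{O}(a)\otimes\mathbb{S}_\lambda\mathcal{R}$, where $\mathbb{S}_\lambda V_0$ occurs in some $D_m$. A scalar matrix $\xi$ acts on $\mathcal{M}$ by $\xi^n$. Hence $a=n-|\lambda|=1-m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{homology}]
Let $h\leq1$, and suppose that $\mathbb{S}_\mu V$ occurs in $H_h(C^{(n)})$. By Lemma \ref{sheaf} and Bott's theorem, $\mu$ is given by \eqref{bott} with $i=n-1-h$ and $a=1-m$, where $m\leq n-1$ and $\mathbb{S}_\lambda V_0$ occurs in $D_m$. Thus
\[
\mu_{i+1}=n-h-m\geq0,
\]
and $\mu$ is a partition of $n$.

Suppose that $\mu_{i+1}\geq1$. Then $\mu$ has at least $i+1=n-h$ rows. This is impossible for $h<0$. For $h=0$ it gives $\mu=(1^n)$, and for $h=1$ it gives $\mu=(1^n)$ or $\mu=(2,1^{n-2})$.

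Suppose that $\mu_{i+1}=0$. Then $h=1$, $m=n-1$ and $i=n-2$. Since $\mu$ is nonincreasing, $\lambda$ has exactly $n-2$ rows. By \eqref{top} and \eqref{littlewood} we have $p_1=n-3$, and the remaining $p_j$ are distinct positive integers with sum $2$. Hence $r=2$, $p_2=2$ and $n\geq6$. This means that $\lambda=(n-3,3,2,2,1^{n-6})$ and $\mu=(n-4,2,1,1)$.
\end{proof}

\section{Identities of $U_1$ in characteristic zero}\label{proof}

We keep the notation of Section \ref{complex} and relate $C^{(n)}$ to Lie polynomials. Let $\mathcal{X}$ be the space with basis $x_B$, $\emptyset\neq B\subseteq\{1,\ldots,N\}$, where $x_{\{i\}}=x_i$. As before, $x_B$ has degree $|B|$ and homological degree $|B|-1$, and $GL(V)$ acts as on $\bigoplus_{r\geq1}\Lambda^rV$. Let $\mathcal{L}$ be the free Lie superalgebra on $\mathcal{X}$. Put $\mathbf{x}=\sum x_B\theta_B$ and define a derivation $d$ of $\mathcal{L}$ by
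\[
d\mathbf{x}=-\tfrac12[\mathbf{x},\mathbf{x}].
\]
The Jacobi identity gives $d^2=0$. The part of homological degree zero is the free Lie algebra $L(V)$, and
\[
dx_i=0,\qquad dx_{\{i,j\}}=-[x_i,x_j]\quad(i<j).
\]
Let $\mathcal{L}^{(n)}$ be the subcomplex of degree $n$. As $n\geq2$, these formulas show that $H_0(\mathcal{L}^{(n)})=0$.

The Wronskian bracket makes $\mathcal{C}[[t]]$ a Lie superalgebra. Let $\hat\rho\colon\mathcal{L}\to\mathcal{C}[[t]]$ be the homomorphism with $\hat\rho(x_B)=z_B$, and let $\rho(f)$ be the constant term of $\hat\rho(f)$.

\begin{lemma}\label{chain}
The map $\rho\colon\mathcal{L}^{(n)}\to C^{(n)}$ is a $GL(V)$-equivariant map of complexes, and $d_0\rho=0$.
\end{lemma}
\begin{proof}
The element $\rho(x_B)=z_{B,0}$ has order $|B|-1$, and each bracket adds one to the order. So $\rho$ takes $\mathcal{L}^{(n)}$ to $C^{(n)}$. By \eqref{split}, the equalities
\[
d_1\hat\rho(f)=\hat\rho(df),\qquad d_0\hat\rho(f)=-[c,\hat\rho(f)]
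\]
hold for the generators of $\mathcal{L}$. In each of them both sides are odd derivations along $\hat\rho$, so they hold for all $f$. Now put $t=0$ and use $c(0)=c'(0)=0$.
\end{proof}

For $1\leq k\leq n$, let $F(k)$ be the span of the monomials
\[
z_{\emptyset,i_1}\cdots z_{\emptyset,i_p}\,z_{\{1\},j_1}\cdots z_{\{k\},j_k},\qquad \sum_r(i_r-1)+\sum_rj_r=k-1.
\]
With the differential $d_0$ it is a complex of $S_k$-modules which does not depend on $N$. It lies in the homological degrees $-p\leq0$. We identify $F(k)_0$ with the space of homogeneous polynomials of degree $k-1$ in $a_1,\ldots,a_k$. Then the restriction of $\rho$ to $P_k$ is the symbol $\varphi$, and its values are cycles. Put $\bar F(k)=F(k)/\varphi(P_k)$.

A monomial of $\mathcal{C}$ of degree $n$ and length $k$ has order $n-1$ exactly when its second indices satisfy the displayed equation. Also, the formula for $d_0z_B$ in \eqref{split} is the same for all nonempty $B$. Consequently, the map induced by $\rho$ from the commutators of length $k$ in $\mathcal{L}^{(n)}$ to the part of length $k$ of $(C^{(n)},d_0)$ is the component of degree $n$ of
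\begin{equation}\label{rows}
\varphi\otimes1\colon P_k\otimes_{S_k}\mathcal{X}^{\otimes k}\longrightarrow F(k)\otimes_{S_k}\mathcal{X}^{\otimes k}.
\end{equation}
Here $S_k$ acts on $\mathcal{X}^{\otimes k}$ with the Koszul signs. The functor $-\otimes_{S_k}\mathcal{X}^{\otimes k}$ is exact, because the characteristic is zero.

\begin{lemma}\label{quasi}
The complex $\bar F(n)$ is exact, and the inclusion $\rho(\mathcal{L}^{(n)})\subseteq C^{(n)}$ induces an isomorphism in homology.
\end{lemma}
\begin{proof}
We use induction on $n$, starting from $\bar F(1)=0$. Put $Q=\rho(\mathcal{L}^{(n)})$ and $\bar C=C^{(n)}/Q$, and filter $\bar C$ by length. By \eqref{rows}, the factors are the components of degree $n$ of $\bar F(k)\otimes_{S_k}\mathcal{X}^{\otimes k}$, $1\leq k\leq n$. They are exact for $k<n$ by the induction hypothesis. Therefore
\begin{equation}\label{barC}
H_h(\bar C)\cong H_h(\bar F(n))\otimes_{S_n}V^{\otimes n},
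\end{equation}
and this vanishes for $h>0$.

The complex $Q$ is zero in negative homological degrees, and $H_0(Q)$ is a quotient of $H_0(\mathcal{L}^{(n)})=0$. The long exact sequence gives $H_h(\bar C)\cong H_h(C^{(n)})$ for $h\leq0$. By Proposition \ref{homology} and Schur--Weyl duality, the homology of $\bar F(n)$ lies in homological degree zero and is a multiple of the sign representation.

However, the sign representation does not occur in $\bar F(n)_0$. For $n\geq3$ a nonzero alternating polynomial in $n$ variables has degree at least $\binom n2>n-1$. For $n=2$ the alternating linear forms are the multiples of $\varphi([x_1,x_2])$. Thus $\bar F(n)$ is exact, and so is $\bar C$ by \eqref{barC}.
\end{proof}

\begin{remark}
The cycles in $F(n)_0$ are the symbols of the invariant $n$-linear operations on $W_1$. The exactness of $\bar F(n)$ in homological degree zero is therefore the main theorem of Dotsenko, Mashurov and Sartayev \cite{DMS}, which the above argument recovers. For Theorem \ref{main} we use the exactness of the whole complex.
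\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T=T(U_1)=T(W_1)$ and let $J$ be the T-ideal generated by $\St_5$. Lemma \ref{standard} gives $J\subseteq T$. We prove by induction on $n$ that every identity of degree $n$ lies in $J$. For $n\leq4$ this is Lemma \ref{basis4}. Let $n\geq5$, and let $T_n$ and $J_n$ be the components of degree $n$ of $T\cap L(V)$ and $J\cap L(V)$. It is enough to show that $T_n=J_n$.

Let $\mathcal{I}$ be the kernel of $\rho$ on $\mathcal{L}^{(n)}$. By \eqref{rows} and Lemma \ref{symbol}, we have $\mathcal{I}_0=T_n$, and $\mathcal{I}_1$ is spanned by the elements
\[
f(x_{\{i,j\}},x_{i_2},\ldots,x_{i_{n-1}}),\qquad f\in T\cap P_{n-1}.
\]
The differential of such an element is $\pm f([x_i,x_j],x_{i_2},\ldots,x_{i_{n-1}})$, which lies in $J$ by the induction hypothesis. Hence $T_n/J_n$ is a quotient of $H_0(\mathcal{I})$. By Lemma \ref{quasi} there is an exact sequence of $GL(V)$-modules
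\[
H_1(C^{(n)})\cong H_1(\mathcal{L}^{(n)}/\mathcal{I})\longrightarrow H_0(\mathcal{I})\longrightarrow H_0(\mathcal{L}^{(n)})=0.
\]
Thus $T_n/J_n$ is a quotient of $H_1(C^{(n)})$.

Suppose that $T_n\neq J_n$, and choose an irreducible submodule $M\cong\mathbb{S}_\mu V$ of $T_n$ with $M\cap J_n=0$. Proposition \ref{homology} leaves two cases.

Let $\mu=(1^n)$ or $\mu=(2,1^{n-2})$. Then the irreducible $S_n$-module $M\cap P_n$ contains a nonzero polynomial which is alternating in $x_1,\ldots,x_{n-1}$. By Lemma \ref{standard} it lies in $J$, a contradiction.

Let $n\geq6$ and $\mu=(n-4,2,1,1)$. A highest weight vector $f$ of $M$ has degrees $n-4$, $2$, $1$, $1$ in $x_1$, $x_2$, $x_3$, $x_4$. Linearizing in $x_2$ gives an equivalent identity which is linear in four variables and involves only one other variable. By Proposition \ref{fourprop}, it follows from the identities of degree $5$. These lie in $J$ by the induction hypothesis. Hence $f\in J$, again a contradiction.
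\end{proof}

Molev \cite[Theorem 1]{Mol} proved that $P_n/(P_n\cap T(W_1))$ is isomorphic, as an $S_n$-module, to the space of harmonic polynomials of degree $n-1$ in $n$ variables. Theorem \ref{main} transfers this description to the variety defined by the standard identity.

\begin{corollary}
In characteristic zero, the variety of Lie algebras defined by $\St_5$ is generated by $W_1$. Its $n$-th codimension is the number of permutations in $S_n$ with exactly $n-1$ inversions.
\end{corollary}

\section{Graded identities of $U_1$ for arbitrary gradings}\label{gradings}

The next lemma is well known, and we include its short proof.

\begin{lemma}\label{aut}
Every automorphism of $U_1$ is induced by a substitution $t\mapsto\xi t$ or $t\mapsto\xi t^{-1}$, where $\xi\in K^*$.
\end{lemma}
\begin{proof}
If $w\in U_1$ has highest term a multiple of $e_i$ with $i>0$, then for $j>i$ the element $(\ad w)^ke_j$ has highest term a nonzero multiple of $e_{j+ki}$. A similar statement holds for lowest terms. Hence $\ad w$ is locally finite only for $w\in Ke_0$. The set of eigenvalues of $\ad e_0$ is $\mathbb{Z}$, so an automorphism takes $e_0$ to $\pm e_0$. Composing with $t\mapsto t^{-1}$ if necessary, we may assume that it fixes $e_0$. Then it takes $e_i$ to $\xi_ie_i$, where $\xi_{i+j}=\xi_i\xi_j$ for $i\neq j$. These relations give $\xi_i=\xi_1^i$.
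\end{proof}

\begin{proof}[Proof of Theorem \ref{graded}]
Write $U_1=\bigoplus_{g\in G}L_g$. The algebra $U_1$ is finitely generated, hence so is $G$. A character $\chi\in\widehat G=\mathrm{Hom}(G,K^*)$ acts on $U_1$ by the automorphism which multiplies $L_g$ by $\chi(g)$. The action is faithful because the support generates $G$. The characters separate the elements of $G$, so the $L_g$ are the common eigenspaces of $\widehat G$. By Lemma \ref{aut} we may regard $\widehat G$ as a group of substitutions $t\mapsto\xi t^{\pm1}$.

Suppose that $G$ is infinite. Then $\widehat G$ is an infinite abelian group. A substitution $t\mapsto\xi t^{-1}$ commutes with only four substitutions, so it cannot lie in $\widehat G$. Hence every $e_i$ is a common eigenvector, and it lies in some $L_{g_i}$. We have $g_{i+j}=g_i+g_j$ for $i\neq j$, and therefore $g_i=ig_1$. Thus $G$ is the infinite cyclic group generated by $g_1$. This proves (ii).

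Suppose that $G$ is finite. Choose $t_0\in K^*$ with trivial stabilizer in $\widehat G$. Let $w\in U_1$, $g\in G$ and $n\geq1$. By the Chinese remainder theorem there is $w_1\in U_1$ which is congruent to $w$ modulo $(t-t_0)^n$ and vanishes to order at least $n$ at the other points of the orbit of $t_0$. Then
\[
\sum_{\chi\in\widehat G}\chi(g)^{-1}\chi(w_1)
\]
lies in $L_g$ and is congruent to $w$ modulo $(t-t_0)^n$. So the derivatives of order less than $n$ at $t_0$ of an element of $L_g$ can be prescribed arbitrarily.

It follows that a multilinear graded identity $f$ of degree $n$ has zero symbol. Hence $f$ is an ordinary identity once the degrees of the variables are ignored. By Theorem \ref{main}, it is a linear combination of polynomials
\[
[\St_5(m_1,\ldots,m_5),x_{j_1},\ldots,x_{j_r}],
\]
where the $m_i$ are commutators in the variables of $f$. These commutators are homogeneous in the $G$-grading, and (i) follows. The last statement of the theorem follows from (i), (ii) and Theorem \ref{FKthm}.
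\end{proof}

\begin{remark}\label{charp}
Theorem \ref{main} fails over every infinite field $K$ of characteristic $p>0$. Indeed, if $0\neq D\in U_1$, then $D^p$ is a derivation which commutes with $D$. Hence $D^p=uD$ with $u\in K(t)$ and $u'=0$, so that $(\ad D)^p=u\ad D$. Therefore $U_1$ and $W_1$ satisfy the identity
\[
[(\ad x)^py,[x,y]]\equiv0.
\]
On the other hand, consider the Lie algebra with basis $e_a$, $a\in K$, and product $[e_a,e_b]=(b-a)e_{a+b}$. It satisfies $\St_5$, since the symbol of $\St_5$ vanishes over $\mathbb{Z}$. At $x=e_0$, $y=e_a+e_1$ the displayed polynomial takes the value $(a^p-a)(1-a)e_{a+1}$, which is nonzero for $a\notin\mathbb{F}_p$. We do not determine a basis of the ordinary identities in positive characteristic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bah} Yu. Bahturin, \textit{Identical relations in Lie algebras}, 2nd ed., De Gruyter, Berlin, 2021.

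\bibitem{BFPRW} Yu. Berest, G. Felder, S. Patotski, A. C. Ramadoss, T. Willwacher, \textit{Representation homology, Lie algebra cohomology and the derived Harish-Chandra homomorphism}, J. Eur. Math. Soc. \textbf{19} (2017), 2811--2893.

\bibitem{Bott} R. Bott, \textit{Homogeneous vector bundles}, Ann. of Math. \textbf{66} (1957), 203--248.

\bibitem{Dot} V. Dotsenko, \textit{Homology of the Lie algebra of vector fields on the line with coefficients in symmetric powers of its adjoint representation}, Funct. Anal. Appl. \textbf{40} (2006), 91--96.

\bibitem{DMS} V. Dotsenko, F. Mashurov, B. Sartayev, \textit{Invariant operations on vector fields on the line are Lie polynomials}, arXiv:2611.11900 (2026).

\bibitem{FF} B. L. Feigin, D. B. Fuchs, \textit{Invariant skew-symmetric differential operators on the line and Verma modules over the Virasoro algebra}, Funct. Anal. Appl. \textbf{16} (1982), 114--126.

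\bibitem{FR} F. Ferrari Ruffino, \textit{Graded identities of the Virasoro algebra}, arXiv:2608.28721 (2026).

\bibitem{FDK} C. Fidelis, D. Diniz, P. Koshlukov, \textit{$\mathbb{Z}$-graded identities of the Virasoro algebra}, J. Algebra \textbf{640} (2024), 401--431.

\bibitem{FK} C. Fidelis, P. Koshlukov, \textit{$\mathbb{Z}$-graded identities of the Lie algebras $U_1$}, arXiv:2107.10903 (2021).

\bibitem{FK2} C. Fidelis, P. Koshlukov, \textit{$\mathbb{Z}$-graded identities of the Lie algebras $U_1$ in characteristic 2}, arXiv:2112.15048 (2021).

\bibitem{FKK} J. A. Freitas, P. Koshlukov, A. Krasilnikov, \textit{$\mathbb{Z}$-graded identities of the Lie algebra $W_1$}, J. Algebra \textbf{427} (2015), 226--251.

\bibitem{KK} A. A. Kirillov, M. L. Kontsevich, \textit{The growth of the Lie algebra generated by two generic vector fields on the line}, Vestnik Moskov. Univ. Ser. 1 Mat. Mekh. (1983), no. 4, 15--20.

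\bibitem{MS} F. A. Mashurov, B. K. Sartayev, \textit{A vanishing criterion for Lie elements in a free Novikov algebra}, arXiv:2609.08538 (2026).

\bibitem{Mol} A. I. Molev, \textit{On the algebraic structure of the Lie algebra of vector fields on the line}, Math. USSR-Sb. \textbf{62} (1989), 83--94.

\bibitem{PR} G. Pogudin, Yu. P. Razmyslov, \textit{Prime Lie algebras satisfying the standard Lie identity of degree 5}, J. Algebra \textbf{468} (2016), 182--192.

\bibitem{Raz} Yu. P. Razmyslov, \textit{Simple Lie algebras satisfying the standard Lie identity of degree 5}, Math. USSR-Izv. \textbf{26} (1986), 553--590.

\bibitem{SS} S. V. Sam, A. Snowden, \textit{GL-equivariant modules over polynomial rings in infinitely many variables}, Trans. Amer. Math. Soc. \textbf{368} (2016), 1097--1158.

\bibitem{Wey} J. Weyman, \textit{Cohomology of vector bundles and syzygies}, Cambridge Tracts in Mathematics \textbf{149}, Cambridge Univ. Press, 2003.

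\end{thebibliography}
\end{document}
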